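\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Ques}[Thm]{Question}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}

\title{Word problem for flops of blown-up Wehler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Two smooth projective varieties are {\em $K$-equivalent} if their canonical
divisors have the same pull-back to some common resolution. Flops give the
basic examples. Totaro asked whether isomorphism of varieties can be decided
by an algorithm (see \cite{Poonen2}). This paper is about the corresponding
question for flops:

\begin{Ques}\label{question}
Is there an algorithm which, given two birational smooth projective varieties
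over $\overline{\mathbb{Q}}$, decides whether they are $K$-equivalent, or
whether they are connected by flops?
\end{Ques}

Birational minimal models are always connected by flops \cite{Kawamata3}.
Between varieties of general type there are only finitely many birational
maps, and they can be computed (\cite{Poonen2}~Remark~12.3). Further positive
results, on isomorphisms and on maps of bounded degree, are in \cite{Yasuda}
and \cite{Truong}. In the negative direction, it is undecidable whether an
automorphism of a variety moves a given point into a given subvariety
\cite{Poonen1}, and whether two semifree DG algebras are derived Morita
equivalent \cite{MR}.

We answer Question~\ref{question} negatively, and we show that flops alone are
responsible. Undecidability occurs inside a single smooth family in which the
isomorphism problem and the birationality problem are both trivial.

\begin{Thm}\label{main}
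For every $n \ge 65$ there are a smooth projective family $\{Y_a\}$ of
$n$-dimensional varieties over $T = \mathbb{P}^{n-1} \times \mathbb{P}^{n-1}$,
defined over $\mathbb{Q}$, and a point $o \in T(\mathbb{Q})$ with the
following properties.

(1) The $Y_a$ are blow-ups of one Calabi--Yau manifold. They are pairwise
non-isomorphic and have no non-trivial automorphisms.

(2) Two of them are connected by flops if and only if they are $K$-equivalent,
and if and only if they are derived equivalent.

(3) No algorithm decides, for $a \in T(\mathbb{Q})$, whether $Y_a$ is
connected to $Y_o$ by flops.

(4) When it is so connected, the number of flops required is not bounded by
any computable function of $a$.
\end{Thm}

In fact we realize the word problem of an arbitrary finitely presented group
by flops (Theorem~\ref{word}).

The Calabi--Yau manifold is a special hypersurface of multidegree
$(2,\dots,2)$ in a product of projective lines. The birational geometry of the
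generic one was determined by Cantat and Oguiso \cite{CO}. Using flops to move
the centers of a blow-up along an orbit is an idea of Lesieutre
\cite{Lesieutre1}. Recording a linear action by further blow-ups goes back to
\cite{Lesieutre2} and \cite{DO}. The group theory is a version for reflections
of Mihailova's construction \cite{Mihailova}. What we add is that any two
reflection representations given by symmetric matrices occur simultaneously as
tangent actions of flops on a smooth hypersurface, and that they govern
$K$-equivalence completely.

All equivalences are taken over $\mathbb{C}$. By a {\em flop} we mean the flop
of a small contraction of a $K$-trivial extremal ray. We write $D(Y)$ for
$D^b(\text{Coh}(Y))$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Blown-up Wehler variety}

Let $n \ge 4$, and let $q = (q_{jk})$ and $q' = (q'_{jk})$ be symmetric
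rational $n \times n$ matrices whose diagonal entries are $1$. They may be
degenerate. With $e_1, \dots, e_n$ the standard basis of $\mathbb{C}^n$, define
reflections
\[
r_j(v) = v - 2q(e_j,v)e_j, \qquad r'_j(v) = v - 2q'(e_j,v)e_j.
\]
Let $\Lambda \subset GL_n(\mathbb{Q}) \times GL_n(\mathbb{Q})$ be the group
generated by the $n$ pairs $(r_j,r'_j)$.

Let $x_0, x_1, \dots, x_n$ be affine coordinates on $(\mathbb{P}^1)^{n+1}$.
Let $V$ be the space of polynomials in $x_1, \dots, x_n$ of degree at most $2$
in each variable, and $V_0 \subset V$ the span of the monomials whose total
degree lies in $[3, 2n-3]$. Put
\[
\begin{split}
f &= \sum_{j,k} q_{jk}x_jx_k
+ (x_1 \cdots x_n)^2 \sum_{j,k} q'_{jk}x_j^{-1}x_k^{-1}, \\
F &= (f+f_0) + x_0f_1 + x_0^2(f+f_2),
\end{split}
\]
where $f_0, f_2 \in V_0$ and $f_1 \in V$. We regard $F$ as a section of
$\mathcal{O}(2,\dots,2)$ and call its zero locus $X$. It contains the four
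{\em marked points}
\[
P_{\epsilon} = (\epsilon; 0, \dots, 0), \qquad
P'_{\epsilon} = (\epsilon; \infty, \dots, \infty)
\qquad (\epsilon = 0, \infty).
\]
Inverting $x_0$ exchanges $f_0$ and $f_2$. Inverting all of $x_1, \dots, x_n$
preserves $V_0$ and exchanges $q$ and $q'$. Local computations at the marked
points therefore need only be made at $P_0$.

For $0 \le j \le n$, let $\pi_j: X \to S = (\mathbb{P}^1)^n$ be the projection
which forgets $x_j$. Write $F = A_jx_j^2 + B_jx_j + C_j$, and let
$\Sigma_j \subset S$ be the zero locus of the section $(A_j,B_j,C_j)$ of
$\mathcal{O}_S(2,\dots,2)^{\oplus 3}$. An automorphism of $S$ of the form
$x_j \mapsto c_jx_{\sigma(j)}^{\pm 1}$, with $\sigma$ a permutation, will be
called {\em monomial}.

\begin{Lem}\label{general}
The following hold for $(f_0,f_1,f_2)$ in a dense Zariski open set.

(1) Every monomial of $V$ occurs in $f_1$, and $X$ is smooth.

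(2) Each section $(A_j,B_j,C_j)$ is transversal to zero. The locus $\Sigma_j$
is non-empty and contains the image of no marked point.

(3) The identity is the only monomial automorphism preserving the hypersurface
$f_1 = 0$.
\end{Lem}

\begin{proof}
(1) We call {\em axes} the lines through the marked points in the directions
of $x_1, \dots, x_n$. On the $j$-th axis through $P_0$ we have $F = x_j^2$.
So an axis meets $X$ only at its marked point.

Take a point of $(\mathbb{P}^1)^n$ having $b$ coordinates equal to $\infty$
and $c$ coordinates in $\mathbb{C}^*$. The total degrees of the monomials of
$V$ which do not vanish there are $2b, 2b+1, \dots, 2b+2c$. One of these lies
in $[3,2n-3]$ unless $b+c \le 1$ or $b \ge n-1$. Hence the space
\[
V_1 = V_0 + x_0V + x_0^2V_0
\]
has no base point outside the axes, and the linear system spanned by all the
$F$ has only the marked points as base points. Since
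$\partial F/\partial x_0(P_0) = f_1(0) \ne 0$, Bertini's theorem applies.

(2) Let $\ell$ be a line of $(\mathbb{P}^1)^{n+1}$ in the direction of $x_j$.
Suppose that $\ell$ meets an axis. If it does so outside the marked points,
then $F \vert_{\ell} \ne 0$. If it passes through $P_0$, then
$F \vert_{\ell}$ is $x_j^2$ or $f_1(0)x_0$, which is again non-zero. So these
lines do not contribute to $\Sigma_j$.

Suppose that $\ell$ meets no axis. We claim that
$V_1 \to H^0(\ell, \mathcal{O}(2))$ is surjective. The image is spanned by
monomials and has no base point, so it contains $1$ and $x_j^2$. If $j = 0$,
or if $x_0 \in \mathbb{C}^*$ along $\ell$, then $x_j$ comes from $x_0V$.
Otherwise, the total degrees of the monomials of $V$ which restrict to
non-zero multiples of $x_j^e$ form an interval $I+e$, with $I$ independent of
$e$. Both $I$ and $I+2$ meet $[3,2n-3]$, hence so does $I+1$. This proves the
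claim.

Over the open subset of $S$ parametrizing such lines, the universal zero locus
of $(A_j,B_j,C_j)$ is thus an affine subbundle of codimension $3$. Generic
smoothness gives the transversality. Finally $\Sigma_j$ is non-empty, being an
intersection of three ample divisors.

(3) The polynomial $f_1$ would be an eigenvector of the automorphism. This is
impossible for a non-trivial scaling, since all monomials occur. Any other
monomial automorphism permutes the $3^n$ monomials up to scalars and fixes at
most $3^{n-1}$ of them. It has at most $2 \cdot 3^{n-1}$ cycles, which bounds
the dimension of each eigenspace. The group of monomial automorphisms has
dimension $n$, and $2 \cdot 3^{n-1} + n < 3^n$.
\end{proof}

We fix $f_0,f_1,f_2$ as in the lemma with rational coefficients. Then $X$ is a
Calabi--Yau manifold of dimension $n$. By the Lefschetz theorem,
$\text{Pic}(X)$ is freely generated by the pull-backs $h_0, \dots, h_n$ of
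$\mathcal{O}_{\mathbb{P}^1}(1)$. Let $\ell_j$ be a fiber of $\pi_j$ over
$\Sigma_j$. We have $(h_i \cdot \ell_j) = \delta_{ij}$, so the $h_i$ span the
extremal rays of the nef cone.

Over $S \setminus \Sigma_j$ the morphism $\pi_j$ is a finite double cover. Let
$\iota_j$ be its involution. Near $\Sigma_j$, the morphism $\pi_j$ is a smooth
base change of
\[
\{Ax^2+Bx+C = 0\} \subset \mathbb{P}^1 \times \mathbb{A}^3
\longrightarrow \mathbb{A}^3,
\]
whose source is the total space of
$\mathcal{O}_{\mathbb{P}^1}(-1)^{\oplus 2}$. The quadratic forms with an
ordered pair of roots form the total space of
$\mathcal{O}_{\mathbb{P}^1 \times \mathbb{P}^1}(-1,-1)$, and forgetting either
root is the blow-up of the zero section. Thus $\iota_j$ is a family of
standard flops of $(-1,-1)$-curves, parametrized by $\Sigma_j$. The pull-back
of the divisor $C_j = 0$ is the sum of the divisor $x_j = 0$ and its
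conjugate, whence
\begin{equation}\label{picard}
\iota_j^*h_j = -h_j + 2\sum_{i \ne j}h_i, \qquad
\iota_j^*h_i = h_i \quad (i \ne j).
\end{equation}
Let $W$ be the group of birational maps generated by
$\iota_0, \dots, \iota_n$.

The functions $x_1, \dots, x_n$ are local coordinates of $X$ at
$P_{\epsilon}$, and their inverses are local coordinates at $P'_{\epsilon}$.
We use them to identify the four tangent spaces with $\mathbb{C}^n$.

\begin{Lem}\label{tangent}
Each $\iota_j$ is an isomorphism near the marked points.

(1) For $j \ge 1$, the map $\iota_j$ fixes each marked point. Its differential
is $r_j$ at $P_{\epsilon}$ and $r'_j$ at $P'_{\epsilon}$.

(2) The map $\iota_0$ exchanges $P_0$ with $P_{\infty}$ and $P'_0$ with
$P'_{\infty}$. Its differentials are the identity.
\end{Lem}

\begin{proof}
The first assertion follows from Lemma~\ref{general}~(2).

(1) Let $\mathfrak{m}$ be the maximal ideal of $\mathcal{O}_{X,P_0}$. The
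equation $F = 0$ gives $x_0 \in \mathfrak{m}^2$. Hence
$B_j \equiv 2\sum_{k \ne j}q_{jk}x_k$ modulo $\mathfrak{m}^2$, while
$A_j(P_0) = 1$. Therefore
\[
\iota_j^*x_j = -x_j - B_j/A_j
\equiv x_j - 2\sum_{k=1}^n q_{jk}x_k \pmod{\mathfrak{m}^2},
\]
and the other coordinates are unchanged.

(2) The points $P_0$ and $P_{\infty}$ form a fiber of $\pi_0$, and $\iota_0$
preserves $x_1, \dots, x_n$.
\end{proof}

Our $X$ is not generic, so we prove the part of the description in \cite{CO}
which we need.

\begin{Lem}\label{bir}
(1) Every birational self-map of $X$ has the form $\phi \circ w$ with
$\phi \in \text{\rm Aut}(X)$ and $w \in W$.

(2) If $\phi \in \text{\rm Aut}(X)$ maps $\{P_{\epsilon}, P'_{\epsilon}\}$
onto $\{P_{\delta}, P'_{\delta}\}$ for some $\epsilon$ and $\delta$, then
$\phi$ is the identity.
\end{Lem}

\begin{proof}
(1) Since $K_X = 0$, a birational self-map $\psi$ is an isomorphism in
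codimension $1$. Put $h = \sum h_i$ and measure degrees against $h^{n-1}$. All
the $h_i$ have the same degree $c > 0$. The classes $(\psi \circ w)^*h$ are
effective, so we can choose $w \in W$ for which the degree is minimal. Write
$\phi = \psi \circ w$ and $\phi^*h = \sum d_ih_i$.

By (\ref{picard}), replacing $w$ by $w \circ \iota_j$ adds $(2n-2)cd_j$ to the
degree. Hence all $d_j \ge 0$, and $\vert \phi^*h \vert$ is free. As $h$ is
very ample, $\phi$ is a morphism. It is birational, contracts no divisor and
has a smooth target, so it is an isomorphism.

(2) The automorphism $\phi$ preserves the nef cone, so it permutes the $h_i$.
We have $h^0(X,h_i) = 2$ by the K\"unneth formula, so $\phi$ extends to
$(\mathbb{P}^1)^{n+1}$. At a marked point, the direction of $x_0$ is the only
coordinate direction not tangent to $X$. Hence $\phi = \phi_0 \times \phi_1$
on $\mathbb{P}^1 \times S$.

The factor $\phi_1$ preserves the set consisting of $(0,\dots,0)$ and
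$(\infty,\dots,\infty)$, so it is monomial. The points of $X$ over this set
are the marked points, so $\phi_0$ preserves $\{0,\infty\}$. Comparing the
coefficients of $x_0$ in $F$, we see that $\phi_1$ preserves the hypersurface
$f_1 = 0$. By Lemma~\ref{general}~(3), $\phi_1$ is the identity. Then $\phi$
is the identity or $\iota_0$. But $\iota_0$ is not an automorphism, because
$\iota_0^*h_0$ is not nef.
\end{proof}

Let $T \cong \mathbb{P}^{n-1} \times \mathbb{P}^{n-1}$ be the variety of pairs
$a = (H,H')$ of hyperplanes of $\mathbb{C}^n$. The group $\Lambda$ acts on it.
For $a \in T$ and $\epsilon \in \{0,\infty\}$, we first blow up $X$ at
$P_{\epsilon}$ and $P'_{\epsilon}$. We then blow up the linear subspaces
$\mathbb{P}(H)$ and $\mathbb{P}(H')$ of the respective exceptional divisors.
Let
\[
\mu: Y = Y_a^{\epsilon} \to X
\]
be the result. We abbreviate $Y_a = Y_a^0$. These varieties form a smooth
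projective family over $T$, defined over $\mathbb{Q}$.

Let $E,E'$ be the strict transforms of the first exceptional divisors, and
$D,D'$ the second ones. Up to a scalar, $Y$ has a unique holomorphic $n$-form,
and its divisor is
\begin{equation}\label{canonical}
K_Y = (n-1)(E+E') + n(D+D').
\end{equation}
We denote the support of this divisor by $N_Y$. It is the exceptional locus of
$\mu$.

\begin{Lem}\label{flops}
(1) $-K_Y$ is $\mu$-ample.

(2) $Y_a^{\epsilon}$ has exactly $n+1$ flops, and they are induced by the
$\iota_j$. For $j \ge 1$ the flop is $Y_b^{\epsilon}$ with $b = (r_j,r'_j)a$.
For $j = 0$ it is $Y_a^{\delta}$ with $\delta \ne \epsilon$.

(3) If $Y_a^{\epsilon} \to Y_b^{\delta}$ is an isomorphism, then
$\epsilon = \delta$, $a = b$, and the isomorphism is the identity.
\end{Lem}

\begin{proof}
(1) Let $\mathfrak{m}$ be the ideal of $P_{\epsilon}$, and $z$ a local
coordinate whose differential defines $H$. Put
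$\mathfrak{a} = (z) + \mathfrak{m}^2$. Near $P_{\epsilon}$, the morphism $\mu$
is the blow-up of $\mathfrak{m}\mathfrak{a}$, and
\[
\mathfrak{m}\mathcal{O}_Y = \mathcal{O}_Y(-E-D), \qquad
\mathfrak{a}\mathcal{O}_Y = \mathcal{O}_Y(-E-2D).
\]
So $-K_Y = (-2E-3D) + (n-3)(-E-D)$ is the sum of a $\mu$-ample and a $\mu$-nef
divisor there. The same holds near $P'_{\epsilon}$.

(2) The flopping curves of $\iota_j$ avoid the marked points. By
Lemma~\ref{tangent}, $\iota_j$ therefore lifts to a flop with the stated
target.

Conversely, let $C \subset Y$ be an irreducible curve with
$(K_Y \cdot C) = 0$. It is not contained in $N_Y$ by (1), so it is disjoint
from $N_Y$ by (\ref{canonical}). The $\ell_j$ are also disjoint from $N_Y$,
and thus $C \equiv \sum (h_j \cdot C)\ell_j$ with non-negative coefficients.
If $C$ spans an extremal ray, that ray is spanned by some $\ell_j$.

(3) An isomorphism preserves the divisor (\ref{canonical}), whose connected
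components are the non-trivial fibers of $\mu$. So it descends to an
automorphism of $X$ taking $\{P_{\epsilon},P'_{\epsilon}\}$ to
$\{P_{\delta},P'_{\delta}\}$. This is the identity by Lemma~\ref{bir}~(2).
Comparing the centers of $D$ and $D'$ on the first blow-up, we get $a = b$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{$K$-equivalence and derived equivalence}

We first treat a single flop. The result is due to Bondal and Orlov \cite{BO}.
We include a proof for our families of curves, using the argument of
\cite{Kawamata2}~Proposition~3.1.

\begin{Prop}\label{single}
Each flop $Y \dashrightarrow Y^+$ of Lemma~\ref{flops}~(2) induces an
equivalence $D(Y) \cong D(Y^+)$.
\end{Prop}

\begin{proof}
Suppose that the flop is induced by $\iota_j$, so that $Y$ and $Y^+$ both lie
over $S$ by $\pi_j$. Let $p: \tilde Y \to Y$ and $p^+: \tilde Y \to Y^+$ be the
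common blow-up, with exceptional divisor $\Theta$. The functor
$\Phi = Rp^+_*Lp^*$ has the right adjoint
\[
\Psi = Rp_*(Lp^{+*}(-) \otimes \mathcal{O}(\Theta)).
\]
We show that the unit and the counit are isomorphisms. This can be checked
over small affine open subsets $S' \subset S$, and it is clear if $S'$ avoids
$\Sigma_j$. So we may assume that $S'$ avoids the images of the marked points.

Put $L = \mathcal{O}_Y(-h_j)$ and
$L^+ = \mathcal{O}_{Y^+}(h_j - 2\sum_{i \ne j}h_i)$. Over $S'$, both varieties
are closed in $\mathbb{P}^1 \times S'$. Their derived categories are therefore
generated, as thick subcategories, by $\{\mathcal{O}, L\}$ and by
$\{\mathcal{O}, L^+\}$. From (\ref{picard}) and the degrees on a fiber of
$p^+$ we get $p^*L = p^{+*}L^+ \otimes \mathcal{O}(\Theta)$. Both blow-ups have
centers of codimension $2$, so $\mathcal{O}$ and $\mathcal{O}(\Theta)$ have
derived direct image $\mathcal{O}$ on either side. Hence
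\[
\Phi(\mathcal{O}) = \mathcal{O}, \quad \Phi(L) = L^+, \quad
\Psi(\mathcal{O}) = \mathcal{O}, \quad \Psi(L^+) = L.
\]
On these generators, the unit and the counit are endomorphisms of line bundles
which are invertible outside a subset of codimension $2$. So they are
invertible everywhere.
\end{proof}

For the converse we use the canonical section to locate point objects, as in
\cite{Kawamata1} and \cite{Toda}. We need the following facts on an exact
$\mathbb{C}$-linear equivalence $\Phi: D(Y) \to D(Z)$ between smooth
projective varieties.

(a) $\Phi$ is a Fourier--Mukai functor, and conjugation by it takes the kernels
$\Delta_*\mathcal{O}_Y$ and $\Delta_*\omega_Y$ to $\Delta_*\mathcal{O}_Z$ and
$\Delta_*\omega_Z$. In particular it gives an isomorphism
$H^0(\omega_Y) \cong H^0(\omega_Z)$ compatible with the actions of these
spaces on objects (\cite{Huybrechts}~Theorem~5.14 and the proof of
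Proposition~6.1).

(b) An object of $D(Z)$ with finite support, only scalar endomorphisms and no
self-extensions of negative degree is a shift of a point sheaf
(\cite{Huybrechts}~Lemma~4.5).

(c) If $\Phi(\mathcal{O}_y)$ is a shift of a point sheaf, then there is a
morphism $\psi$ from a neighborhood of $y$ to $Z$ such that
$\Phi(\mathcal{O}_{y'})$ is the same shift of $\mathcal{O}_{\psi(y')}$ for all
$y'$ in the neighborhood (\cite{Huybrechts}~Corollary~6.14).

\begin{Lem}\label{points}
If $D(Y_a) \cong D(Y_b)$, then there is a birational map
$Y_a \dashrightarrow Y_b$ which is an open immersion near $N_{Y_a}$.
\end{Lem}

\begin{proof}
Write $Y = Y_a$ and $Z = Y_b$, let $\Phi$ be an equivalence, and let
$y \in N_Y$. The canonical section of $Y$ acts by zero on $\mathcal{O}_y$. By
(a), that of $Z$ acts by zero on $\Phi(\mathcal{O}_y)$. So every cohomology
sheaf $\mathcal{G}$ of $\Phi(\mathcal{O}_y)$ is supported in $N_Z$.

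We also have $\mathcal{G} \otimes \omega_Z \cong \mathcal{G}$ by (a), and
$\omega_Z^{-1}$ is ample on $N_Z$ by Lemma~\ref{flops}~(1). The Hilbert
polynomial of $\mathcal{G}$ is therefore constant, and its support is finite.
By (b) and (c) we obtain a morphism $\psi$ near $y$. It is injective because
$\Phi$ is an equivalence. Since $Y$ and $Z$ are smooth of the same dimension,
it is an open immersion. The maps obtained from different points $y$ agree on
the overlaps of their domains.
\end{proof}

\begin{Lem}\label{marks}
If a birational map $\psi: Y_a \dashrightarrow Y_b$ contracts no component of
$N_{Y_a}$, then $b \in \Lambda a$.
\end{Lem}

\begin{proof}
The map $\psi$ preserves the holomorphic $n$-form up to a scalar. By
(\ref{canonical}), it takes the divisors $\{E,E'\}$ of $Y_a$ to the divisors
$\{E,E'\}$ of $Y_b$, and likewise for $\{D,D'\}$.

Regard $\psi$ as a birational self-map of $X$ and write $\psi = \phi \circ w$
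as in Lemma~\ref{bir}~(1). By Lemma~\ref{tangent}, $w$ is an isomorphism near
$P_0$ and $P'_0$ and takes them to $P_{\epsilon}$ and $P'_{\epsilon}$ for some
$\epsilon$. Its two differentials form an element $\lambda \in \Lambda$.

The centers of $E$ and $E'$ on $X$ are $P_0$ and $P'_0$. So $\phi$ maps
$\{P_{\epsilon},P'_{\epsilon}\}$ onto $\{P_0,P'_0\}$. By
Lemma~\ref{bir}~(2), we have $\psi = w$ and $\epsilon = 0$. Then $\psi$ acts by
$\lambda$ on the exceptional divisors of the first blow-up. It takes the
centers of $D$ and $D'$ for $a$ to those for $b$, which means
$b = \lambda a$.
\end{proof}

\begin{Thm}\label{orbit}
The following are equivalent for $a, b \in T$.

(1) $b \in \Lambda a$.

(2) $Y_a$ and $Y_b$ are connected by flops.

(3) $Y_a$ and $Y_b$ are $K$-equivalent.

(4) $Y_a$ and $Y_b$ are isomorphic in codimension $1$.

(5) $D(Y_a) \cong D(Y_b)$.
\end{Thm}

\begin{proof}
Lemma~\ref{flops}~(2) shows that (1) implies (2). Flops are $K$-equivalences,
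so (2) implies (3). A divisor contracted by a birational map of smooth
varieties has discrepancy zero on one side and positive discrepancy on the
other, so (3) implies (4). Lemma~\ref{marks} shows that (4) implies (1).

Finally, (2) implies (5) by Lemma~\ref{flops}~(2) and
Proposition~\ref{single}, and (5) implies (1) by Lemmas~\ref{points} and
\ref{marks}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Word problem}

It remains to choose $q$ and $q'$. Let
\[
G = \langle g_1, \dots, g_d \mid R_1, \dots, R_m \rangle
\qquad (d, m \ge 1)
\]
be a finitely presented group. Let $\Gamma$ be the free product of $2d+1$
groups of order $2$, with generators $s_0, \dots, s_{2d}$. For a word $u$ in
the $g_i^{\pm 1}$, let $\bar u \in \Gamma$ be obtained by substituting
$s_{2i-1}s_{2i}$ for $g_i$, and put
\[
\gamma_u = \bar u s_0 \bar u^{-1}.
\]
Let $M \subset \Gamma \times \Gamma$ be generated by the pairs
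\begin{equation}\label{pairs}
(s_i, s_i), \quad (s_i, \bar R_l s_i \bar R_l^{-1})
\qquad (0 \le i \le 2d, \ 1 \le l \le m).
\end{equation}

\begin{Lem}\label{group}
We have $(1, \gamma_v\gamma_u^{-1}) \in M$ if and only if $u = v$ in $G$.
\end{Lem}

\begin{proof}
Let $J \subset \Gamma$ be the normal closure of the commutators
$s_i\bar R_ls_i\bar R_l^{-1}$. The two entries of each pair (\ref{pairs}) agree
modulo $J$. On the other hand, $M$ contains the diagonal and the elements
$(1, s_i\bar R_ls_i\bar R_l^{-1})$, so it contains $1 \times J$. Thus
$(1,\gamma) \in M$ if and only if $\gamma \in J$.

The $\bar R_l$ are central in $\Gamma/J$. If $u = v$ in $G$, then
$\bar u^{-1}\bar v$ is central there, and $\gamma_u = \gamma_v$ in $\Gamma/J$.

For the converse, divide $\Gamma/J$ by the $\bar R_l$. The quotient is the free
product $\hat G * \langle s_0 \rangle$, where
\[
\hat G = \langle G, s_1, s_3, \dots, s_{2d-1} \mid
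s_{2i-1}^2 = 1, \ s_{2i-1}g_is_{2i-1} = g_i^{-1} \rangle.
\]
The group $\hat G$ is obtained from $G$ by successively amalgamating
$\langle g_i \rangle \rtimes \mathbb{Z}/2$ along $\langle g_i \rangle$, so it
contains $G$. If $\gamma_u = \gamma_v$ in $\Gamma/J$, then $u^{-1}v \in G$
commutes with $s_0$ in this free product. Hence it is trivial.
\end{proof}

Let $U$ be the geometric representation of the Coxeter group $\Gamma$. It has
a basis $\alpha_0, \dots, \alpha_{2d}$ and an invariant symmetric form with
$(\alpha_i,\alpha_i) = 1$ and $(\alpha_i,\alpha_k) = -1$ for $i \ne k$. The
action is $s_i(v) = v - 2(\alpha_i,v)\alpha_i$. Let $\xi$ be the linear form
with $\xi(\alpha_i) = 1$ for all $i$, and let $U_0$ be its kernel.

\begin{Lem}\label{stabilizer}
The stabilizer of $U_0$ in $\Gamma$ is trivial.
\end{Lem}

\begin{proof}
By \cite{Humphreys}~\S 5.4, the vector $\gamma(\alpha_i)$ has non-negative
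coordinates if $\gamma s_i$ is longer than $\gamma$, and non-positive
coordinates otherwise. For $\gamma \ne 1$, the second case occurs exactly when
$s_i$ is the last letter of the reduced word of $\gamma$. So $\xi \circ \gamma$
takes both signs on the basis and is not proportional to $\xi$.
\end{proof}

\begin{Thm}\label{word}
Let $n \ge (2d+1)(m+1)$. There are matrices $q, q'$ and a computable map
$u \mapsto a_u$ from words in the $g_i^{\pm 1}$ to $T(\mathbb{Q})$ such that
$Y_{a_u}$ and $Y_{a_v}$ are connected by flops if and only if $u = v$ in $G$.
\end{Thm}

\begin{proof}
List the pairs (\ref{pairs}) as $(t_1,t'_1), \dots, (t_n,t'_n)$, with
repetitions if necessary. An element $\gamma s_i\gamma^{-1}$ acts on $U$ as the
reflection in the integral unit vector $\gamma(\alpha_i)$. Choose such vectors
$\beta_j$ and $\beta'_j$ for $t_j$ and $t'_j$, and put
\[
q_{jk} = (\beta_j,\beta_k), \qquad q'_{jk} = (\beta'_j,\beta'_k).
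\]
Define $\theta, \theta': \mathbb{C}^n \to U$ by $\theta(e_j) = \beta_j$ and
$\theta'(e_j) = \beta'_j$. Both maps are surjective, because the pairs
$(s_i,s_i)$ are on the list. They satisfy
\[
\theta \circ r_j = t_j \circ \theta, \qquad
\theta' \circ r'_j = t'_j \circ \theta'.
\]
For $(\gamma,\gamma') \in \Gamma \times \Gamma$, put
\[
a(\gamma,\gamma') = (\theta^{-1}(\gamma U_0), \ \theta'^{-1}(\gamma' U_0))
\in T(\mathbb{Q}).
\]
This assignment is injective by Lemma~\ref{stabilizer}, and
\[
(r_j,r'_j) \, a(\gamma,\gamma') = a(t_j\gamma, t'_j\gamma').
\]
Set $a_u = a(1,\gamma_u)$, which is computed from $u$ by multiplying integer
matrices. Then $a_v \in \Lambda a_u$ if and only if
$(1,\gamma_v\gamma_u^{-1}) \in M$. Now apply Lemma~\ref{group} and
Theorem~\ref{orbit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Borisov \cite{Borisov}, refining the theorem of Novikov and Boone, constructed
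a finitely presented group with $12$ relations and unsolvable word problem. By
\cite{HNN}, a countable group with $m$ defining relations embeds in a group
with $2$ generators and $m$ defining relations. So there is a group $G$ with
unsolvable word problem, $d = 2$ and $m = 12$. For it, $(2d+1)(m+1) = 65$.

Take the family of Theorem~\ref{word}, and let $o$ be the point attached to
the empty word. Assertion (1) follows from Lemma~\ref{flops}~(3), and (2) from
Theorem~\ref{orbit}. An algorithm as in (3), applied to $a_u$, would solve the
word problem of $G$.

By Lemma~\ref{flops}~(2) and (3), if $Y_a$ is reached from $Y_o$ by at most $k$
flops, then $a$ is the image of $o$ under a product of at most $k$ of the pairs
$(r_j,r'_j)$. A computable bound on $k$ would reduce the question in (3) to a
finite search. This proves (4).
\end{proof}

\begin{Rem}
(1) The proof also shows that an orbit problem for the birational automorphism
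group of the Calabi--Yau manifold $X$ is unsolvable. One cannot decide whether
some birational self-map, biregular near $P_0$ and $P'_0$, takes one given pair
of tangent hyperplanes at these points to another.

(2) The bound $65$ comes from the size of the presentation and is presumably
far from optimal. We do not know whether a family as in Theorem~\ref{main}
exists in dimension $3$, where flops first appear.

(3) The varieties $Y_a$ have Kodaira dimension $0$ but are not minimal. Our
method does not tell whether birational equivalence of Calabi--Yau manifolds
is decidable.
\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
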